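\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{theorem}

\theorembodyfont{\rmfamily}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\square$\par\vspace{3mm}}

\begin{document}

\begin{center}
{\textsf{\Huge Relaxation of the real box-ball system}}
\vspace{2mm}\\
{\textsf{\Huge to the generalized Gibbs ensemble}}
\vspace{8mm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
The Kerov--Kirillov--Reshetikhin bijection turns the box-ball system into a
free motion of riggings. We use it to determine the long time behavior of
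infinite random states of the box-ball system with real lengths, that is,
of the ultradiscrete Toda lattice. Every translation invariant ergodic
initial law with ball density less than $1/2$ and absolutely continuous
local conditional distributions converges to the generalized Gibbs ensemble
with the same soliton density. No time average is taken. It follows that
these ensembles are the only invariant laws in this class.
\end{abstract}

\section{Introduction}
The box-ball system \cite{TS} is a deterministic evolution of balls on a
line in which every state is made of solitons. It is solved by the
Kerov--Kirillov--Reshetikhin (KKR) bijection \cite{KKR}: the rows of the
rigged configuration are conserved and the riggings move linearly
\cite{KOSTY,KSY}. Sakamoto \cite{S} showed how to read this bijection from
local energies. His description locates each soliton even when solitons
overlap, and it does not require the state to be cut at a boundary. These
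are the two features needed to pass from finitely many solitons to a gas of
positive density.

The basic question about such a gas is whether it comes to equilibrium. An
integrable system cannot forget its conserved quantities. It is expected to
forget everything else, and so to converge locally to a \emph{generalized
Gibbs ensemble} \cite{RDYO}. This hypothesis underlies generalized
hydrodynamics \cite{CDY,BCDF}, which was developed for the box-ball system
in \cite{KMP}.

Convergence to equilibrium is classical for free particles, harmonic
crystals and hard rods \cite{Kal,LL,DS}. All of these reduce to a free system
by one change of coordinates. For the box-ball system and the Toda lattice
the scattering shift depends on both colliding solitons, and the rigorous
results we know are of a different kind. They construct invariant measures
\cite{CKST,CST,FNRW,FG}, compute effective speeds \cite{FNRW,Ag}, or give
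the macroscopic evolution of soliton densities \cite{CS}. We are not aware
of a theorem giving local convergence from a general non-equilibrium state
for a system of this type.

The aim of this paper is to prove such a theorem for the box-ball system
with real lengths, also known as the ultradiscrete Toda lattice \cite{NTS}.
Theorem \ref{th:main} states that every regular initial law converges to the
generalized Gibbs ensemble with the same soliton density. Regularity is an
ergodicity and absolute continuity condition (Definition \ref{def:reg}). It
holds, for instance, if the lengths of blocks and gaps are two independent
i.i.d.\ sequences with arbitrary densities and finite means, the gaps being
longer on average. No mixing rate and no higher moment is assumed. Theorem
\ref{th:inv} then classifies the regular invariant laws. Real lengths are
essential, since both statements fail on the integer lattice
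(Remark \ref{rem:lattice}).

The proof rests on one observation. If the size of a single soliton is
decreased by $\eps$ at time $0$, then at time $t$ this soliton is displaced
by a distance of order $\eps t$, while everything to the left of its new
position is \emph{exactly} unchanged. A small change of size hardly affects
the initial law, so the position of the soliton is asymptotically uniform
among the positions allowed to it. Kallenberg \cite{Kal} used absolute
continuity of velocities in a similar way for particles without interaction.
We claim no novelty for the scattering transform, which is a real form of
the results of \cite{KSY,MIT,KiS,Tak}, or for the ensembles, which are the
continuous counterparts of those in \cite{FG,KMP}. We include proofs of what
we need about both.

Section \ref{sec:bbs} describes the system and its scattering data.
Section \ref{sec:main} defines the ensembles and states the two theorems,
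which are proved in Section \ref{sec:proof}. Section \ref{sec:sum} is a
summary. Appendix \ref{app:kkr} treats the real KKR bijection, and Appendix
\ref{app:gge} the construction of the ensembles.

\section{The real box-ball system and its scattering data}\label{sec:bbs}
A \emph{state} is a locally finite union $\eta=\bigcup_n[x_n,y_n)\subset\RR$
with $x_n<y_n<x_{n+1}$. Its \emph{lengths} are $Q_n=y_n-x_n$ and
$E_n=x_{n+1}-y_n$. Its height function $S$ has slope $1$ on $\eta$ and slope
$-1$ elsewhere. If there are infinitely many intervals, we require that
$S(x)/x$ tend to one and the same negative limit as $x\to\pm\infty$. The
carrier and the time evolution are
\[
W(x)=S(x)-\inf_{y\le x}S(y),\qquad T\eta=\{x\notin\eta\mid W(x)>0\}.
\]
The height function of $T\eta$ is $S-2W$, so $T\eta$ is again a state. With
$W_n=W(y_n)$, its endpoints and lengths are given by
\[
x_n'=y_n,\qquad Q_n'=\min(E_n,W_n),\qquad E_n'=E_n+Q_{n+1}-Q_n'.
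\]
These are the ultradiscrete Toda equations. For integer endpoints, $T$ is the
evolution of \cite{TS}. Note that $T\eta\cap(-\infty,a)$ depends only on
$\eta\cap(-\infty,a)$.

A state is \emph{generic} if its lengths are linearly independent over
$\mathbb{Q}$. To each local minimum $x_n$ of $S$ we attach the height that
must be climbed in order to reach a lower point, on either side:
\begin{equation}\label{eq:size}
s_n=\inf_{y:\,S(y)<S(x_n)}\ \max_{z\text{ between }x_n\text{ and }y}
\bigl(S(z)-S(x_n)\bigr).
\end{equation}
We call $(x_n,s_n)$ the \emph{soliton} of position $x_n$ and size $s_n$. In
the language of \cite{S}, the soliton is placed at the top of its group in
the local energy distribution. For a finite state its \emph{rigging} is
\begin{equation}\label{eq:rig}
J_n=x_n-2\sum_{k<n}\min(s_k,s_n).
\end{equation}

Conversely, let $R$ be an unordered list of $N$ pairs $(s_i,J_i)$ with
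$s_i>0$ and $J_i\in\RR$. The \emph{sweep} selects its elements one at a time.
If $I$ is the set already selected, the next element is an $i\notin I$ which
minimizes
\[
J_i+2\sum_{j\in I}\min(s_i,s_j).
\]
Let $x_n(R)$ be the minimum at the $n$th step. Put
\[
R^t=\{(s_i,J_i+ts_i)\},\qquad \eta(R)=\bigcup_n\,[x_n(R),x_n(R^1)).
\]

\begin{proposition}\label{prop:kkr}
(1) The numbers $x_n(R)$ do not depend on how ties are broken, and are
continuous in $R$. The set $\eta(R)$ is a state with $N$ intervals of total
length $\sum_i s_i$, and $T\eta(R)=\eta(R^1)$.

(2) $R$ is determined by $\eta(R)$. The lengths of $\eta(R)$ generate the
same subgroup of $\RR$ as the numbers $s_i$ and $J_i-J_k$.

(3) A generic finite state equals $\eta(R)$ for the list $R$ given by
(\ref{eq:size}) and (\ref{eq:rig}). Its sizes are distinct, and the sweep
selects the solitons from left to right without ties.
\qed
\end{proposition}

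\begin{example}
For $\eta=[0,5)\cup[6,9)$ the list is $R=\{(7,0),(1,4)\}$. The sweeps of $R$,
$R^1$ and $R^2$ give $(0,6)$, $(5,9)$ and $(6,16)$. Hence
$T\eta=[5,6)\cup[9,16)$, as one also finds with the carrier.
\qed
\end{example}

Now let $\eta$ be any generic state. We show in Appendix \ref{app:kkr} that
$T\eta$ is generic, that its sizes are distinct and are those of $\eta$, and
that only finitely many solitons cross a given point in one step. Thus
solitons can be followed in time by their sizes. Write $x_i^t$ for the
position of soliton $i$ in $T^t\eta$, and put
\[
A_{t,x}=\{j\mid x_j^t<x\},\qquad A=A_{0,0}.
\]
For $u\ge0$ we define the \emph{frontier}
\begin{equation}\label{eq:phi}
\phi_{t,x}(u)=x-tu+2\sum_{j\in A\setminus A_{t,x}}\min(u,s_j)
-2\sum_{j\in A_{t,x}\setminus A}\min(u,s_j),
\end{equation}
and its distance from its running maximum,
\[
g_{t,x}(u)=\sup_{y\le x}\phi_{t,y}(u)-\phi_{t,x}(u)
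=\sup_{y\le x}\Bigl(2\sum_{y\le x_j^t<x}\min(u,s_j)-(x-y)\Bigr).
\]
The function $g_{t,x}$ depends only on the solitons to the left of $x$ at
time $t$. As $x$ grows, $g_{t,x}(u)$ decreases at unit speed until it reaches
$0$, and it jumps up by $2\min(u,s_j)$ after $x_j^t$. Therefore
\begin{equation}\label{eq:idle}
\int_a^b\one\{g_{t,x}(u)=0\}\,dx
=b-a-2\sum_{a\le x_j^t<b}\min(u,s_j)+g_{t,b}(u)-g_{t,a}(u).
\end{equation}

\begin{lemma}\label{lem:front}
Let $\eta$ be generic.

(1) The number $J_i:=\phi_{t,x_i^t}(s_i)$ does not depend on $t$, and
$\phi_{t,y}(s_i)<J_i$ for all $y<x_i^t$.

(2) $g_{t,x}(u)$ is nondecreasing and $2$-Lipschitz in $u$, and
$g_{t,x}(0)=0$.

(3) $g_{t,x}\equiv0$ at the zeros of the carrier of $T^t\eta$, and at no other
point except possibly positions of solitons. Between two such zeros the state
is $\eta(R)$, where $R$ is formed by (\ref{eq:rig}) from the solitons between
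them.
\qed
\end{lemma}

By (1), $x_i^t$ is the first point at which the frontier reaches $J_i$.
Consequently
\begin{equation}\label{eq:member}
\begin{array}{ll}
J_j\le\phi_{t,x}(s_j)+g_{t,x}(s_j)&\text{if }j\in A_{t,x},\\
J_j\ge\phi_{t,x}(s_j)+g_{t,x}(s_j)&\text{if }j\notin A_{t,x},
\end{array}
\end{equation}
and, for $i\ne j$,
\begin{equation}\label{eq:gap}
|x_i^t-x_j^t|>2\min(s_i,s_j).
\end{equation}
By (3), the solitons determine the state.

\section{Generalized Gibbs ensembles and relaxation}\label{sec:main}
We first specify the initial laws. Recall that translation invariant laws of
states, with a finite mean number of intervals per unit length, correspond
through their Palm measures to stationary sequences
$(Q_n,E_n)_{n\in\mathbb{Z}}$ with finite means.

\begin{definition}\label{def:reg}
Such a law $\mu$ is \emph{regular} if it is ergodic, the mean of $Q_0$ is less
than that of $E_0$, and for every $n$ the conditional law of
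$(Q_k,E_k)_{|k|\le n}$ given all other lengths is almost surely absolutely
continuous.
\qed
\end{definition}

The condition on the means says that the ball density is less than $1/2$.
Under a regular law almost every state is generic. Let $\rho(ds)$ be the mean
number of solitons per unit length with size in $ds$. It is a finite measure,
and $\int s\,\rho(ds)$ is the ball density. Put
\begin{equation}\label{eq:sigma}
\sigma(u)=1-2\int\min(u,s)\,\rho(ds),\qquad
\sigma_\infty=\lim_{u\to\infty}\sigma(u)>0,\qquad \lambda=\rho/\sigma .
\end{equation}
Here $\sigma(u)$ is the vacancy number per unit length for rows of length $u$.

Next we define the ensembles. Let $\mathcal L$ be the set of nonzero
absolutely continuous measures $\lambda$ on $(0,\infty)$ with
$\int(1+s)\lambda(ds)<\infty$. For $\lambda\in\mathcal L$, take a Poisson
process on $[0,\infty)\times(0,\infty)$ with intensity $dx\,\lambda(du)$ and
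scan it from left to right. Accept a point $(x,u)$ if $g_x(u)=0$, where $g_x$
is computed as above from the points already accepted. Let $P_\lambda$ be the
law of the accepted points. The process regenerates whenever $g_x\equiv0$. It
alternates between exponential idle periods, on which $g_x\equiv0$, and busy
periods.

\begin{proposition}\label{prop:gge}
The busy periods have finite mean. The stationary version of the process is
the set of solitons of a random state, whose law $\nu_\lambda$ is regular.
The probability $\sigma_\lambda(u)$ that $g_0(u)=0$ under $\nu_\lambda$ is the
unique bounded solution of
\begin{equation}\label{eq:dress}
\sigma_\lambda(u)=1-2\int\min(u,s)\,\sigma_\lambda(s)\,\lambda(ds),
\end{equation}
and the soliton density of $\nu_\lambda$ is $\sigma_\lambda\lambda$.
\qed
\end{proposition}

We call $\nu_\lambda$ a \emph{generalized Gibbs ensemble}. To explain the
name, write $\lambda(s)$ for the density of $\lambda$, and let
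$\Lambda=\int\lambda(ds)$. By (\ref{eq:idle}), the restriction of $P_\lambda$
to $[0,L]$ is given on the event $g_L\equiv0$ by
\begin{equation}\label{eq:gibbs}
e^{-\Lambda L}\prod_n e^{-\beta(s_n)}\,dx_n\,ds_n,\qquad
\log\lambda(s)=-\beta(s)-2\int\min(s,u)\,\lambda(du).
\end{equation}
The change of variables between $(x_n,s_n)$ and $(x_n,y_n)$ is piecewise
linear with integer coefficients in both directions, so it preserves Lebesgue
measure. Thus (\ref{eq:gibbs}) is the Gibbs weight of the conserved quantity
$\sum_n\beta(s_n)$, and the second formula is the thermodynamic Bethe ansatz
equation.

We give states the topology of vague convergence of their left and right
endpoints.

\begin{theorem}\label{th:main}
Let $\mu$ be a regular law, and define $\lambda$ by (\ref{eq:sigma}). Then
$\lambda\in\mathcal L$, the ensemble $\nu_\lambda$ has the same soliton
density as $\mu$, and
\[
T^t\mu\longrightarrow\nu_\lambda\qquad(t\to\infty)
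\]
weakly.
\qed
\end{theorem}

\begin{theorem}\label{th:inv}
A regular law is invariant under $T$ if and only if it equals $\nu_\lambda$
for some $\lambda\in\mathcal L$.
\qed
\end{theorem}

\begin{example}
Let $p>q>0$ and
\[
\lambda(s)=\frac{\gamma^2}{\sinh^2(\gamma s+\delta)},\qquad
\gamma=\frac{p-q}{2},\qquad \coth\delta=\frac{p+q}{p-q}.
\]
Then $\Lambda=q$ and $e^{-\beta(s)}=pq\,e^{-(p-q)s}$. Since
$\sum s_n=\sum Q_n$, formula (\ref{eq:gibbs}) shows that the $Q_n$ and $E_n$
are independent exponential variables with rates $p$ and $q$. This is the
invariant law of \cite{CST}. If the exponential laws are replaced by any two
densities with finite means in the same order, Theorem \ref{th:main} still
applies. The limit remembers these densities only through $\rho$.
\qed
\end{example}

\begin{remark}\label{rem:lattice}
Some continuity assumption is necessary. If $Q_n=1$ and $E_n\ge1$ for all $n$,
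then $T$ is the translation by $1$, so every translation invariant law of such
states is invariant. More generally, the difference of the riggings of two
solitons of equal size is conserved. On the integer lattice this gives many
invariant laws with the same soliton density, as in \cite{FNRW}.
\qed
\end{remark}

\section{Proof of Theorem \ref{th:main} and Theorem \ref{th:inv}}
\label{sec:proof}
Fix a regular law $\mu$, with expectation $\EE$. Let
$\omega=\{(x_i^0,s_i)\}$ be the initial set of solitons, and let $\theta_x$ be
the translation which moves $x$ to the origin. The Palm measure $P^0$ is the
finite measure characterized by Campbell's formula
\begin{equation}\label{eq:camp}
\EE\sum_i\Psi(\theta_{x_i^0}\omega,x_i^0)
=\int dP^0(\omega)\int_\RR\Psi(\omega,x)\,dx .
\end{equation}
Under $P^0$ there is a soliton at the origin, which we label $0$. Taking
$\Psi(\omega,x)=F(\omega)\one\{0\le x+x_0^t(\omega)<1\}$, we get
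\begin{equation}\label{eq:mt}
\EE\sum_{0\le x_i^t<1}F(\theta_{x_i^0}\omega)=\int F\,dP^0 .
\end{equation}
In particular the translation invariant law $T^t\mu$ has soliton density
$\rho$. Since $0\le g_{t,x}(u)\le2u$, taking expectations in (\ref{eq:idle})
gives, for every $t$,
\begin{equation}\label{eq:pidle}
\mu\bigl(g_{t,0}(u)=0\bigr)=\sigma(u),\qquad
\mu\bigl(g_{t,0}\equiv0\bigr)=\sigma_\infty .
\end{equation}

We need two lemmas. The first is the only place where absolute continuity is
used for more than genericity.

\begin{lemma}\label{lem:ac}
Let $\hat\omega=\omega\setminus\{(0,s_0)\}$. Under $P^0$, the conditional law
of $s_0$ given $\hat\omega$ is absolutely continuous. In particular
$\lambda\in\mathcal L$.
\end{lemma}
{\bf Proof.}
Number the intervals so that $x_0=0$. Condition on the event that the
excursion of $W$ containing the interval $0$ consists of the intervals
$-k,\dots,l$, and on all lengths with index outside $[-k,l]$. The remaining
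$2(k+l+1)$ lengths have a density. By Proposition \ref{prop:kkr} they are
mapped injectively and piecewise linearly to the $2(k+l+1)$ numbers
\[
x_{-k},\dots,x_{-1},\ x_1,\dots,x_{l+1},\ s_{-k},\dots,s_l ,
\]
which therefore have a density too. So $s_0$ has a conditional density given
the other numbers in this list. These numbers and the outside lengths
determine $\hat\omega$. Conditioning on $\hat\omega$ alone gives a mixture of
absolutely continuous laws.
\qed

By (\ref{eq:sigma}), $\sigma$ solves (\ref{eq:dress}). Hence
$\sigma_\lambda=\sigma$, and $\nu_\lambda$ has soliton density $\rho$.

The second lemma locates the frontier on the scale $t$. Define the effective
speed
\[
v(u)=\sigma_\infty\int_0^u\frac{ds}{\sigma(s)^2}.
\]
We have $\sigma'(u)=-2\rho(u,\infty)$ and $\sigma''=2\lambda\sigma$. The
function $\psi=\sigma v$ satisfies $\psi'=\sigma'v+\sigma_\infty/\sigma$. Hence
$\psi''=2\lambda\psi$ and $\psi(0)=0$. Also $\psi'(\infty)=1$, because
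$u\rho(u,\infty)\to0$. Integrating, we obtain
\begin{gather}
\psi(u)=u-2\int\min(u,s)\,\psi(s)\,\lambda(ds),\label{eq:psi}\\
c(u):=\sigma(u)v'(u)=1-2\int_u^\infty\bigl(v(s)-v(u)\bigr)\rho(ds).
\label{eq:c}
\end{gather}
Note that $c=\sigma_\infty/\sigma\ge\sigma_\infty$. Put
\[
N^-_{t,x}(u)=\#\{j\in A\setminus A_{t,x}\mid s_j>u\},\qquad
N^+_{t,x}(u)=\#\{j\in A_{t,x}\setminus A\mid s_j>u\}.
\]
The right derivative of $\phi_{t,x}$ at $u$ is
$-t+2N^-_{t,x}(u)-2N^+_{t,x}(u)$. For a real number $a$ we write
$a^\pm=\max(\pm a,0)$.

\begin{lemma}\label{lem:lln}
Every sequence of times tending to infinity has a subsequence along which,
$P^0$-almost everywhere,
\[
\frac1t\,\phi_{t,\xi t}(u)\to\sigma(u)\bigl(\xi-v(u)\bigr),\qquad
\frac1t\,N^\pm_{t,\xi t}(u)\to\int_u^\infty\bigl(\xi-v(s)\bigr)^\pm\rho(ds),
\]
uniformly for $\xi$ and $u$ in bounded subsets of $[0,\infty)$.
\end{lemma}
{\bf Proof.}
By the ergodic theorem, almost surely
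$t^{-1}\sum_j\delta_{(x_j^0/t,s_j)}\to dx\,\rho(ds)$ weakly on bounded ranges
of $x$, and $\phi_{0,x}(u)/x\to\sigma(u)$ as $|x|\to\infty$. The second
convergence holds also for $u=\infty$, so it is uniform in $u$ by
monotonicity. Thus $J_j=x_j^0(\sigma(s_j)+o(1))$. It follows that
$|x_j^0|\le2|J_j|/\sigma_\infty$ for all but finitely many $j$, and that
\begin{equation}\label{eq:Jlln}
\frac1t\sum_j\delta_{(J_j/t,\,s_j)}\to dJ\,\lambda(ds)
\end{equation}
weakly on bounded ranges of $J$. Next,
$t^{-1}\#\{j\mid s_j>K,\ |x_j^0|\le Cts_j\}$ converges in $L^1(\mu)$ to its
mean $2C\int_K^\infty s\,\rho(ds)$, as one sees by truncating the sizes. Choose
a subsequence along which this convergence is almost sure for all integers $C$
and $K$. Then, for every $C$,
\begin{equation}\label{eq:tail}
\lim_{K\to\infty}\limsup_t\frac1t\,
\#\{j\mid s_j>K,\ |x_j^0|\le Cts_j\}=0 .
\end{equation}
The two ergodic limits and (\ref{eq:tail}) are unaffected by translating
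$\omega$, so all of these properties hold $P^0$-almost everywhere. Fix such an
$\omega$.

Let $0\le\xi_t\to\xi$, $x=\xi_tt$ and $f_t=\phi_{t,x}/t$, with $t\ge4$. By
(\ref{eq:member}) and $0\le g(u)\le2u$,
\begin{equation}\label{eq:cross}
\begin{array}{ll}
0\le J_j\le tf_t(s_j)+2s_j&\text{if }j\in A_{t,x}\setminus A,\\
tf_t(s_j)\le J_j\le 2s_j&\text{if }j\in A\setminus A_{t,x}.
\end{array}
\end{equation}
Solitons of the first kind give the convex corners of $f_t$, and those of the
second kind give the concave corners. Hence $f_t$ is concave wherever
$f_t(u)<-2u/t$, and convex wherever $f_t(u)>2u/t$. Since $f_t(0)=\xi_t\ge0$ and
$f_t$ has slope $-1$ for large $u$, this forces
\[
-u\le f_t(u)\le\xi_t+2u/t .
\]
So every soliton in (\ref{eq:cross}) has $|J_j|\le t(\xi_t+s_j)$. Let $m_t^+$
and $m_t^-$ be the measures $t^{-1}\sum\delta_{s_j}$, summed over the first
and the second kind respectively. By (\ref{eq:Jlln}) and (\ref{eq:tail}) they
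are bounded and tight on $[0,\infty)$. In particular the $f_t$ are uniformly
Lipschitz.

Let $f$ be a locally uniform limit point of $f_t$. By (\ref{eq:member}) and
(\ref{eq:Jlln}), $m_t^\pm\to f^\pm\lambda$ weakly along the same times. Passing
to the limit in (\ref{eq:phi}) gives
\[
f(u)=\xi-u-2\int\min(u,s)\,f(s)\,\lambda(ds).
\]
By (\ref{eq:dress}) and (\ref{eq:psi}), $\xi\sigma-\psi$ solves this equation,
and by Lemma \ref{lem:uniq} it is the only solution of linear growth. Thus
$f=\sigma(\xi-v)$ and $f^\pm\lambda=(\xi-v)^\pm\rho$. The sequence $\xi_t$ was
arbitrary and $\rho$ has no atoms, so the convergence is uniform.
\qed

We come to the main point. Let $H$ be a measurable function, with values in
$[0,1]$, of a set of solitons on the negative half line. Write
\[
H^t_x=H\bigl(\theta_x\{(x_j^t,s_j)\mid j\in A_{t,x}\}\bigr).
\]

\begin{proposition}\label{prop:key}
Let $h\ge0$ be continuous with compact support in $(0,\infty)$. Then
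\[
\Delta_t(H):=\EE\sum_{0\le x_i^t<1}H^t_{x_i^t}\,h(s_i)
-\EE\Bigl[H^t_0\int h(u)\,\one\{g_{t,0}(u)=0\}\,\lambda(du)\Bigr]
\]
tends to $0$ as $t\to\infty$, uniformly in $H$.
\end{proposition}
{\bf Proof.}
By (\ref{eq:pidle}) we have $\Delta_t(1)=0$, so
$\Delta_t(1-H)=-\Delta_t(H)$. It is therefore enough to prove
$\liminf_t\inf_H\Delta_t(H)\ge0$. For this we may restrict $t$ to a
subsequence as in Lemma \ref{lem:lln}. Let $\eps>0$ be small. The constants $C$
and those in $O(\eps)$ below depend only on $\rho$ and $h$.
\vspace{3mm}

\noindent
{\it Step 1. Averaging over the size.}
Call $u$ \emph{allowed} for $\hat\omega$ if $\hat\omega\cup\{(0,u)\}$ is the
set of solitons of a generic state. In that case let $\Theta(\hat\omega,u)$ be
the value of $H^t_{x_0^t}$ for this state. Otherwise put
$\Theta(\hat\omega,u)=1$.

By Lemma \ref{lem:ac}, $P^0=\pi(d\hat\omega)\,p(u|\hat\omega)\,du$ with $\pi$ a
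finite measure. Put $q(u)=h(u)p(u|\hat\omega)$ and
$q_\eps(u)=\eps^{-1}\int_u^{u+\eps}q$. By dominated convergence,
\[
\kappa(\eps):=\int\pi(d\hat\omega)\int|q-q_\eps|\,du\to0\qquad(\eps\to0).
\]
This quantity depends neither on $t$ nor on $H$. By (\ref{eq:mt}), the first
term of $\Delta_t(H)$ equals $\int\pi(d\hat\omega)\int q\,\Theta\,du$.
Replacing $q$ by $q_\eps$, we see that it is at least
\begin{equation}\label{eq:step1}
\int dP^0\,\frac{h(s_0)}{\eps}\int_{s_0-\eps}^{s_0}\Theta(\hat\omega,u)\,du
\;-\;\kappa(\eps).
\end{equation}

\noindent
{\it Step 2. From sizes to positions.}
Fix $\omega$ for which Lemma \ref{lem:lln} holds, with $s=s_0$ in the support
of $h$. Put
\[
I(s)=[\,v(s-\eps)+\eps^2,\ v(s)-\eps^2\,].
\]
For $\xi\in I(s)$ and $u\in[s-\eps,s]$, formula (\ref{eq:c}) gives
\[
1-2\int_u^\infty(\xi-v)^-d\rho=c(s)+O(\eps),\qquad
\int_u^\infty(\xi-v)^+d\rho=O(\eps).
\]
So there is $t_0(\omega)$, independent of $H$, such that for $t\ge t_0$,
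$x\in tI(s)$ and $u\in[s-\eps,s]$,
\begin{gather}
t-2N^-_{t,x}(u)>2,\qquad
0<-\partial_u\phi_{t,x}(u)\le t\,(c(s)+C\eps),\label{eq:slope}\\
\phi_{t,x}(s-\eps)>0>\phi_{t,x}(s).\nonumber
\end{gather}
Hence $\phi_{t,x}$ has exactly one zero $U(x)$ in $(s-\eps,s)$. Between
consecutive solitons $\partial_x\phi_{t,x}=1$, so there $U$ is piecewise linear
with
\begin{equation}\label{eq:Uprime}
U'(x)\ge\frac1{t\,(c(s)+C\eps)} .
\end{equation}

Let $X$ be the set of $x\in tI(s)$ which are not positions of solitons at time
$t$ and which satisfy $\phi_{t,y}(s)<\phi_{t,x}(s)$ for all $y<x$. Up to
finitely many points, $X=\{x\in tI(s)\mid g_{t,x}(s)=0\}$. For $y<x$ the
difference $\phi_{t,x}(u)-\phi_{t,y}(u)$ is nonincreasing in $u$. Thus, for
$x\in X$,
\begin{equation}\label{eq:first}
\phi_{t,y}(U(x))<0=\phi_{t,x}(U(x))\qquad\text{for all }y<x .
\end{equation}
In particular $U$ is injective on $X$.
\vspace{3mm}

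\noindent
{\it Step 3. The change of size is invisible on the left.}
We claim that if $x\in X$ and $u=U(x)$ is allowed, then
$\Theta(\hat\omega,u)=H^t_x$.

By (\ref{eq:first}), $g_{t,x}(u)=0$. For $u'>u$, Lemma \ref{lem:front} (2) and
(\ref{eq:slope}) give
\[
\phi_{t,x}(u')+g_{t,x}(u')\le-\bigl(t-2N^-_{t,x}(u)-2\bigr)(u'-u)<0 .
\]
By (\ref{eq:member}), every $j\in A_{t,x}$ with $s_j>u$ has $J_j<0$, whereas
every $j\notin A$ has $J_j\ge0$. Therefore
\begin{equation}\label{eq:small}
s_j\le u\qquad\text{for all }j\in A_{t,x}\setminus A .
\end{equation}
In particular $0\notin A_{t,x}$.

Let primes refer to the state in which $s_0=s$ is replaced by $u$. Computing
the riggings at time $0$, we find $J_0'=J_0=0$, $J_j'=J_j$ for $j\in A$, and
\[
J_j'=J_j+2\min(s,s_j)-2\min(u,s_j)\qquad\text{for }j\notin A,\ j\ne0 .
\]
So $J_j'\ge J_j$ for all $j$, and by (\ref{eq:small}) equality holds for all
$j\in A_{t,x}$.

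By Lemma \ref{lem:front} (3), the two initial states agree to the left of some
negative point. Hence so do the two states at time $t$, and so do their
solitons sufficiently far to the left. Suppose that $y<x$ and that the solitons
at time $t$ agree on $(-\infty,y)$. Then $\phi'_{t,z}=\phi_{t,z}$ for $z\le y$.
Recall that each soliton sits at the first point where the frontier reaches its
rigging.
\begin{itemize}
\item If $x_j^t=y$, then $j\in A_{t,x}$. So $J_j'=J_j$ and $x_j'^{\,t}=y$.
\item If $x_j'^{\,t}=y$, then $j\ne0$ by (\ref{eq:first}), and
$\phi_{t,y}(s_j)=J_j'\ge J_j$. So $j\in A_{t,x}$, $J_j'=J_j$ and $x_j^t=y$.
\end{itemize}
There is thus no first disagreement, and the solitons agree on $(-\infty,x)$.
By (\ref{eq:first}), $x_0'^{\,t}=x$. This proves the claim.
\vspace{3mm}

\noindent
{\it Step 4. Conclusion.}
By Step 3, $\Theta(\hat\omega,U(x))\ge H_x^t$ for all $x\in X$, whether or not
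$U(x)$ is allowed. The change of variables $u=U(x)$ and (\ref{eq:Uprime}) give,
for $t\ge t_0(\omega)$,
\[
\frac1\eps\int_{s-\eps}^s\Theta(\hat\omega,u)\,du\ge
\frac1{\eps t\,(c(s)+C\eps)}\int_{tI(s)}H_x^t\,\one\{g_{t,x}(s)=0\}\,dx .
\]
The right side is bounded, so the set of $\omega$ with $t<t_0(\omega)$
contributes $o(1)$ as $t\to\infty$. We insert this in (\ref{eq:step1}) and use
(\ref{eq:camp}). The first term of $\Delta_t(H)$ is then at least
\[
\EE\Bigl[H_0^t\cdot\frac1t\sum_{i:\,-x_i^0\in tI(s_i)}
\frac{h(s_i)\,\one\{g_{t,0}(s_i)=0\}}{\eps\,(c(s_i)+C\eps)}\Bigr]
-\kappa(\eps)-o(1).
\]
The set $\{u\mid g_{t,0}(u)=0\}$ is an interval starting at $0$. For a fixed
interval $[0,u^*]$ in its place, the normalized sum involves only the state at
time $0$. By the ergodic theorem it converges almost surely to
\[
\int_0^{u^*}\frac{h(s)\,|I(s)|}{\eps\,(c(s)+C\eps)}\,\rho(ds).
\]
The convergence is uniform in $u^*$ by monotonicity, and the normalized sums
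are bounded by (\ref{eq:gap}). Finally $|I(s)|/\eps\to v'(s)$ uniformly as
$\eps\to0$, and $(v'/c)\rho=\lambda$. Letting $t\to\infty$ and then $\eps\to0$,
we obtain $\liminf_t\inf_H\Delta_t(H)\ge0$.
\qed

Let $\EE_t$ denote expectation under $T^t\mu$. From now on we drop $t$ from
the notation, and put $\chi_x=\one\{g_x\equiv0\}$.

\begin{lemma}\label{lem:markov}
Under $T^t\mu$ conditioned on $\chi_0=1$, the solitons in $[0,\infty)$ converge
in law to $P_\lambda$. The topology is that of weak convergence of point
measures on bounded intervals times $(0,\infty)$.
\end{lemma}
{\bf Proof.}
By (\ref{eq:pidle}) the conditioned intensities are bounded by
$dx\,\rho(ds)/\sigma_\infty$. So the laws are tight, and under any limit law
$P$ there is almost surely no point at a given position. By (\ref{eq:gap}),
under $P$ distinct points have distinct positions.

On the event $\chi_0=1$ we have, for $0\le u\le\infty$,
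\[
\ell_b(u):=\int_0^b\one\{g_x(u)=0\}\,dx
=\sup_{0\le y\le b}\Bigl(y-2\sum_{0\le x_j<y}\min(u,s_j)\Bigr).
\]
This is a bounded continuous function of the points in $[0,\infty)$. Let
$0\le a<b$, let $h$ be as above, and let $F$ be a continuous function, with
values in $[0,1]$, of the points in $[0,a)$. For each $x\in[a,b)$, the product
$\chi_0F$ is a function of the solitons to the left of $x$. Apply Proposition
\ref{prop:key} to it and integrate over $x$, using Campbell's formula. We get
\[
\EE_t\Bigl[\chi_0F\Bigl(\sum_{a\le x_i<b}h(s_i)
-\int h(u)\bigl(\ell_b(u)-\ell_a(u)\bigr)\lambda(du)\Bigr)\Bigr]\to0 .
\]
The integrand is bounded by (\ref{eq:gap}), so the corresponding expectation
under $P$ vanishes. This says that under $P$ the marked point process has
compensator $\one\{g_x(u)=0\}\,dx\,\lambda(du)$ with respect to its own
filtration. The process $P_\lambda$ has the same compensator. The law of a
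marked point process on $[0,\infty)$ with distinct positions is determined by
this compensator \cite{Jac}. Hence $P=P_\lambda$.
\qed

\noindent
{\bf Proof of Theorem \ref{th:main}.}
It remains to remove the conditioning. For $M>0$ put
$w=(M\sigma_\infty)^{-1}\int_{-M}^0\chi_x\,dx$. Then $\EE_tw=1$. By translation
invariance and Lemma \ref{lem:markov},
\[
\EE_tw^2=\frac2{M^2\sigma_\infty}\int_0^M
\EE_t[\ell_b(\infty)\mid\chi_0=1]\,db\;\longrightarrow\;
\frac2{M^2\sigma_\infty}\int_0^M P_\lambda[\ell_b(\infty)]\,db .
\]
The long run fraction of idle time under $P_\lambda$ is
$\sigma_\lambda(\infty)=\sigma_\infty$, so the right side tends to $1$ as
$M\to\infty$. Thus
\begin{equation}\label{eq:w}
\lim_{M\to\infty}\limsup_{t\to\infty}\EE_t|w-1|=0 .
\end{equation}

Let $\Phi$ be a bounded continuous function of the state which depends only on
a bounded window in $(0,\infty)$, and let $a\ge0$. On the event $\chi_0=1$,
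$\Phi\circ\theta_a$ is a function of the solitons in $[0,\infty)$. This
function is continuous at $P_\lambda$-almost every configuration. Indeed, such
a configuration has a point $b$ in the interior of an idle period beyond the
shifted window, and nearby configurations are also idle at $b$. On $[0,b]$ the
state is $\eta(R)$, which depends continuously on the solitons. Therefore
\[
\EE_t[w\Phi]=\frac1M\int_0^M\EE_t[\Phi\circ\theta_a\mid\chi_0=1]\,da
\;\longrightarrow\;\frac1M\int_0^MP_\lambda[\Phi\circ\theta_a]\,da .
\]
By the law of large numbers for regenerative processes, the right side tends to
$\nu_\lambda[\Phi]$ as $M\to\infty$. Together with (\ref{eq:w}) this gives
$\EE_t\Phi\to\nu_\lambda[\Phi]$. By translation invariance the same holds for
any bounded window.
\qed

\noindent
{\bf Proof of Theorem \ref{th:inv}.}
An invariant regular law equals its own limit, so it is some $\nu_\lambda$.
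Conversely, take $\mu=\nu_\lambda$. It is regular, and (\ref{eq:sigma}) returns
the same $\lambda$ by Proposition \ref{prop:gge}. The preceding proof applies
also to $\Phi\circ T$, because on $[0,b]$ the evolved state is $\eta(R^1)$.
Hence $T^{t+1}\mu$ converges both to $T\nu_\lambda$ and to $\nu_\lambda$.
\qed

\section{Summary}\label{sec:sum}
We have proved the generalized Gibbs hypothesis for the box-ball system with
real lengths. A regular initial law converges to an explicit ensemble
determined by its soliton density alone (Theorem \ref{th:main}), and there are
no other regular invariant laws (Theorem \ref{th:inv}). The input from the KKR
theory is that the rigging of a soliton is the value of the frontier at its
position, and that it is constant in time.

The proof gives no rate of convergence. We have not treated initial laws with
a macroscopic profile, or systems of higher rank.

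\appendix
\section{The real KKR bijection}\label{app:kkr}
The following argument is a real version of the 10-elimination
\cite{MIT,KiS}. The sweep is the greedy evaluation of the tau function of
\cite{KSY}.
\vspace{3mm}

\noindent
{\bf Proof of Proposition \ref{prop:kkr}.}
(1) Allow sizes equal to $0$. Write $x_n(t)=x_n(R^t)$ and
\begin{gather*}
Q_n(t)=x_n(t+1)-x_n(t),\qquad E_n(t)=x_{n+1}(t)-x_n(t+1),\\
W_n(t)=\sum_{k\le n}Q_k(t)-\sum_{k<n}Q_k(t+1),
\end{gather*}
with $E_N(t)=\infty$. We claim that $x_n(t)$ is independent of ties, that
$Q_n(t),E_n(t)\ge0$, and that $Q_n(t+1)=\min(E_n(t),W_n(t))$. Given the
inequalities, these equations are equivalent to the equality of sets
$T\eta(R^t)=\eta(R^{t+1})$. Every list is obtained from the empty one by the
following two operations, and both preserve the claim.

{\it Dilation.} Add $a>0$ to every size. At step $n$ of the sweep of $R^t$, the
value of every candidate increases by $(t+2n-2)a$. So the choices are
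unchanged, and every $Q_n(t)$, $E_n(t)$ and $W_n(t)$ increases by $a$.

{\it Insertion.} Add a pair $(0,J)$. Its value is always $J$, and it does not
affect the other candidates. The successive minima of a sweep are
nondecreasing, so $J$ is simply merged into each sequence $(x_n(t))_n$. This
preserves the interlacing of consecutive sequences and the sets $\eta(R^t)$.

If all sizes are positive, the last operation is a dilation, so all lengths are
positive. The equality $\sum Q_n=\sum s_i$ is preserved by both operations.
Continuity holds because a limit of sweeps is a sweep.

(2) By (1), the smallest length is the smallest size. Undo the dilation by this
amount. The riggings of the elements which now have size $0$ are the common
terms of $(x_n(0))$ and $(x_n(1))$, with multiplicity. Remove them and repeat.
This reconstruction and the sweep use only integer linear combinations, which
gives the last assertion.

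(3) Use induction on $N$. Let $a$ be the smallest length, and subtract $a$ from
all lengths, keeping $x_1$ fixed. The minima of $S$ keep their relative
heights, and the maxima are lowered by $a$ relative to them. So each $s_n$
decreases by $a$ and each $x_n$ by $2(n-1)a$, and $J_n$ is unchanged. Exactly
one length vanishes, say $Q_m$ or $E_{m-1}$, and (\ref{eq:size}) gives $s_m=a$.
After this length is removed we have a generic state with $N-1$ intervals,
whose list consists of the pairs $(s_n-a,J_n)$, $n\ne m$. The new position of
$x_m$ is $J_m$, and it differs from the other left endpoints. So the insertion
of $(0,J_m)$ creates no tie, and dilation by $a$ then restores the given state.
\qed

By (2), $T$ preserves the rank of the group generated by the lengths of a
finite state. Hence it preserves genericity of finite states.

Now let $\eta$ be any generic state, and let $[a,b]$ be an excursion of $W$.
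Different excursions do not touch. The sizes of the solitons of $\eta$ in
$[a,b]$ depend only on this excursion, because $S\ge S(a)$ to the left of $b$,
and $S$ goes below $S(a)$ immediately after $b$. The same holds for the
solitons of $T\eta$ in $[a,b]$. Indeed, the height function of $T\eta$ equals
$S(a)-W$ on $[a,b]$. To the right of $b$ it stays at most $S(a)$ and tends to
$-\infty$. So leaving $[a,b]$ on the right requires climbing exactly to the
height $S(a)$, and leaving on the left requires at least as much.

Thus $T$ acts on the solitons of each excursion as it does on the finite state
$\eta\cap[a,b]$. Applying Proposition \ref{prop:kkr} to finite unions of
consecutive excursions, we see that $T\eta$ is generic and has the same
distinct sizes as $\eta$. In one step each soliton stays within the span of its
excursion.
\vspace{3mm}

\noindent
{\bf Proof of Lemma \ref{lem:front}.}
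(1) Within each excursion, $T$ adds $s_i$ to the rigging (\ref{eq:rig}), and
the order of $i$ relative to the solitons of other excursions does not change.
Hence $\phi_{t+1,x_i^{t+1}}(s_i)=\phi_{t,x_i^t}(s_i)$. Now number the solitons
at time $t$ from left to right. For $m<n$, soliton $m$ is strictly preferred to
soliton $n$ in the sweep, which means that
\begin{equation}\label{eq:adm}
x_n-x_m>2\sum_{m\le k<n}\min(s_k,s_n).
\end{equation}
This is the asserted inequality.

(3) Let $x$ be a zero of the carrier. Take finitely many consecutive excursions
preceding $x$, and append a very long interval starting just after $x$, keeping
the state generic. Inequality (\ref{eq:adm}) for the new soliton gives
$g_x\equiv0$ in the limit. Next let $[a,b]$ be an excursion. Its length is
twice the sum of its sizes. So for large $u$ we have $\phi_b(u)=\phi_a(u)$, and
the running maximum of $\phi_x(u)$ is constant on $[a,b]$. The frontier
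increases between solitons, so inside $(a,b)$ it can attain this maximum only
at the position of a soliton. The last assertion is Proposition \ref{prop:kkr}
(3).

(2) Monotonicity and $g(0)=0$ are clear. Start from a zero of the carrier.
Between solitons, $g$ is replaced by $(g-y)^+$ with $y$ a constant, which
preserves the Lipschitz bound. At a soliton of size $s$, the function $g$
vanishes on $[0,s]$ by (1), so adding $2\min(\cdot,s)$ also preserves it.
\qed

\section{Construction of the ensembles}\label{app:gge}
\begin{lemma}\label{lem:uniq}
Let $\lambda\in\mathcal L$. If $|d(u)|\le C(1+u)$ and
$d(u)=-2\int\min(u,s)\,d(s)\,\lambda(ds)$, then $d=0$.
\end{lemma}
{\bf Proof.}
We have $d(0)=0$, $d'(\infty)=0$ and
$d'(u)=d'(0)+2\int_0^ud(s)\lambda(ds)$. If $d'(0)>0$, then $d'\ge d'(0)$
everywhere, a contradiction. The case $d'(0)<0$ is the same. If $d'(0)=0$, then
$d=0$ by Gronwall's inequality.
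\qed

\noindent
{\bf Proof of Proposition \ref{prop:gge}.}
Fix $M$, and let $z(u)$ be the mean of $\int_0^M\one\{g_x(u)=0\}dx$ under
$P_\lambda$. By (\ref{eq:idle}),
\[
z(u)=M-2\int\min(u,s)\,z(s)\,\lambda(ds)+P_\lambda[g_M(u)].
\]
Since $g_M$ is nondecreasing,
$z(u)\le z(\infty)+2\int_u^\infty s\,z(s)\lambda(ds)$. Gronwall's inequality
gives
\[
M=z(0)\le z(\infty)\exp\Bigl(2\int s\,\lambda(ds)\Bigr).
\]
So the expected fraction of idle time is bounded below, and the busy periods
have finite mean. The stationary regenerative process therefore exists, is
ergodic, and has $\sigma_\lambda(\infty)>0$. Its points have intensity
$\sigma_\lambda\lambda$ by construction. Taking expectations in (\ref{eq:idle})
gives (\ref{eq:dress}), and uniqueness is Lemma \ref{lem:uniq}.

Consider the points in finitely many consecutive busy periods, and form the
list $R$ by (\ref{eq:rig}). The acceptance rule gives (\ref{eq:adm}) almost
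surely, so the sweep of $R$ returns the given positions. Given the number of
points, their sizes and relative positions have a joint density. By Proposition
\ref{prop:kkr}, $\eta(R)$ is then almost surely generic and its solitons are
the given points. By Lemma \ref{lem:front} its excursions are the busy periods.
These finite states thus fit together into a state of ball density
$(1-\sigma_\lambda(\infty))/2<1/2$.

Finally, under the Palm measure, different excursions, each taken with the gap
that follows it, are independent. Given the number of intervals, the lengths in
each have a joint density. Extend a block of indices to whole excursions, and
condition on the extended range and on the lengths outside it. The lengths
inside then have a density. Conditioning also on those outside the original
block, and then forgetting the extended range, gives the condition of
Definition \ref{def:reg}.
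\qed

\end{document}
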